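\documentclass[12pt]{article}
\usepackage{times}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\td}{{\rm Td}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\gr}{{\rm Gr}}
\newcommand{\nrm}[1]{\lVert #1 \rVert}

\title{BCOV invariant for nodal families of Calabi-Yau threefolds and conifold transitions.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
We compute the constant term in the asymptotics of the BCOV invariant along a family of Calabi-Yau threefolds which acquires nodes.

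More precisely, we divide the invariant by the cube roots of the normalized vanishing periods and by an explicit monodromy factor. We prove that the limit of this quotient depends only on the nodal threefold, and that it equals the BCOV invariant of any projective small resolution. Hence the BCOV invariant is compatible with conifold transitions.

The proof carries over to dimension three the method of Finski's restriction theorem for Quillen metrics on curves with cusps. Each node is shown to contribute a universal quantity, which is then evaluated on one explicit family. Our family is a pencil of quadrics, and we evaluate by the arithmetic Riemann-Roch theorem.

\tableofcontents

\section{Introduction}

This article explains how the BCOV invariant of a Calabi-Yau threefold changes in a conifold transition.

Let $X$ be a connected smooth projective threefold. For a holomorphic vector bundle $\xi$ over $X$, put $\lambda(\xi):=\otimes_q(\det H^q(X,\xi))^{(-1)^q}$, and extend this notation multiplicatively to integral combinations of bundles. The \emph{BCOV line} is
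\begin{equation}
\lambda(X):=\lambda(\xi_X),\qquad \xi_X:=\sum_{p=1}^{3}(-1)^p\,p\,\Omega_X^p .
\end{equation}
It has two natural norms. A Hermitian metric $g$ on $TX$ gives the \emph{Quillen norm} $\nrm{\cdot}_Q$, which we normalize as in \cite[\S 4.1.1]{GS}, see Section \ref{s_quillen}. If $g$ is K\"ahler, its square is the square of the $L^2$-norm multiplied by the product of regularized determinants $\prod_{p,q}(\det\Delta^{p,q})^{(-1)^{p+q}pq}$. The integral cohomology and the Hodge filtration give the \emph{Hodge norm} $\nrm{\cdot}_H$, which involves no metric, see Section \ref{s_hodge}. For a nonzero meromorphic $3$-form $\eta$, we put
\begin{equation}\label{e_beta}
\beta(X,g,\eta):=\log\frac{\nrm{\cdot}_Q^2}{\nrm{\cdot}_H^2}-\frac1{12}\int_X c_3(TX,g)\log|\eta|_g^2 .
\end{equation}

Suppose that $X$ is Calabi-Yau, by which we mean that $K_X$ is trivial, and let $\eta$ be holomorphic. The \emph{BCOV invariant} of $X$ is
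\begin{equation}\label{e_tau}
\tau(X):=\exp\big(\beta(X,g,\eta)\big)\cdot\nrm{\eta}^{\chi(X)/6},\qquad
\nrm{\eta}^2:=\Big|\int_X\eta\wedge\overline\eta\Big| .
\end{equation}
It depends neither on $g$ nor on $\eta$. It is the invariant of Fang-Lu-Yoshikawa \cite{FLY} and Eriksson-Freixas-Mourougane \cite{EFM}, up to a factor determined by the Hodge numbers and by the torsion in the cohomology of $X$. We have fixed this factor so that no constant appears in the theorems below.

A \emph{conifold transition} \cite{Cl} degenerates $X$ to a threefold with nodes and then replaces each node by a rational curve. It changes the topology, and it is the basic operation by which the moduli spaces of Calabi-Yau threefolds are expected to be connected \cite{Reid}, \cite{GH}. As $\tau$ is the mathematical form of the genus one amplitude of the B-model \cite{BCOV}, one would like to know how its values on the two sides of a transition are related. The corresponding question was answered for Gromov-Witten invariants by Li-Ruan \cite{LR}, and studied for variations of Hodge structure by Lee-Lin-Wang \cite{LLW}. For $\tau$ it has remained open, see Remark \ref{r_earlier}.

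To state our answer, let $\mathscr X$ be a flat projective family over a smooth algebraic curve, and let $t$ be a local coordinate at a point $0$ of this curve.
\begin{equation}\label{e_assump}
\parbox{0.86\textwidth}{\emph{We assume that the fibers $X_t$, for small $t\neq0$, are connected smooth threefolds, that the singularities of $X_0$ are ordinary double points $p_1,\dots,p_k$, and that the relative dualizing sheaf has a nowhere vanishing section $\eta=(\eta_t)$ near $X_0$.}}
\end{equation}
The total space may be singular. Let $m_i\ge1$ be the order in $t$ of the smoothing parameter of $p_i$. Let $S_i\subset X_t$ be the vanishing sphere of $p_i$, and let $v_i\in H^3(X_t,\ZZ)$ be its class. We denote by $\Lambda\subset H^3(X_t,\ZZ)$ the subgroup generated by $v_1,\dots,v_k$, and by $\mu$ its rank. By the Picard-Lefschetz formula, the monodromy is $1\pm N$, where
\begin{equation}
N:H^3(X_t,\ZZ)\to\Lambda,\qquad Nx=\sum_{i=1}^k m_i\langle x,v_i\rangle v_i .
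\end{equation}
Since the $m_i$ are positive, the image of $N$ has finite index in $\Lambda$. We define the \emph{monodromy factor} and the \emph{normalized vanishing periods} by
\begin{equation}\label{e_theta}
\Theta(t):=[\Lambda:{\rm Im}\,N]\cdot\big(\log|t|^{-2}\big)^{\mu},\qquad
\delta_i(t):=\frac{1}{(2\pi)^2\nrm{\eta_t}}\Big|\int_{S_i}\eta_t\Big| .
\end{equation}

\begin{thm}[Restriction theorem]\label{t_restr}
Under assumption (\ref{e_assump}), the limit
\begin{equation}\label{e_limit}
\tau(X_0):=\lim_{t\to0}\ \frac{\tau(X_t)}{\Theta(t)\cdot\prod_{i=1}^k\delta_i(t)^{1/3}}
\end{equation}
exists and is a positive real number. It depends only on $X_0$, and not on the smoothing.
\end{thm}

The main result identifies this number with the invariant of the other side of the transition.

\begin{thm}[Conifold transition theorem]\label{t_trans}
Under assumption (\ref{e_assump}), let $Y\to X_0$ be a projective small resolution. Then $\tau(X_0)=\tau(Y)$. In other words, as $t\to0$,
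\begin{equation}
\tau(X_t)\sim[\Lambda:{\rm Im}\,N]\cdot\big(\log|t|^{-2}\big)^{\mu}\cdot\prod_{i=1}^k\delta_i(t)^{1/3}\cdot\tau(Y).
\end{equation}
\end{thm}

Thus, the BCOV invariant of the smoothings, together with their periods, determines the BCOV invariant of $Y$ exactly. For example, a general quintic containing a plane has $16$ nodes, and it has a small resolution $Y$ which is a complete intersection of bidegrees $(1,1)$, $(1,4)$ in $\PP^1\times\PP^4$. Along a general pencil of quintics through it, we get (see Remark \ref{r_quintic})
\begin{equation}\label{e_quintic}
\tau(X_t)\sim16\cdot\big(\log|t|^{-2}\big)^{15}\cdot\prod_{i=1}^{16}\delta_i(t)^{1/3}\cdot\tau(Y).
\end{equation}

\begin{rem}\label{r_earlier}
a) The leading term of $\log\tau(X_t)$ at a node was predicted in physics, see \cite{Va}, and was obtained in \cite{FLY} for a class of families which includes the mirror quintic. In \cite{EFM}, an expansion with terms in $\log|t|$ and $\log\log|t|^{-1}$ was established in every dimension, and the case of nodes was worked out. Recently, Eriksson-Freixas \cite{EF} studied the leading coefficient for more general singularities. These works do not determine the constant term, and so they do not involve $Y$.

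b) Zhang \cite{Zh} and Fu-Zhang \cite{FZ} studied $\tau$ under blow-ups and proved that it is a birational invariant. This compares different resolutions of $X_0$ with each other, but not with a smoothing. Theorem \ref{t_trans} is consistent with their result, since $\tau(X_0)$ does not depend on $Y$.

c) We treat only nodes. Other extremal transitions are not covered by our theorems.
\end{rem}

Our plan of proof is borrowed from Finski \cite{Fin}, who showed that the renormalized Quillen metric of a degenerating family of curves with cusps restricts to that of the normalization of the singular curve. He first makes all the metrics standard near the nodes, which forces him to leave the K\"ahler category. He deduces that every node contributes the same universal constant, and he then reads off this constant from a family where it is known by other means. We follow these three steps, with the small resolution in place of the normalization. One new difficulty is that in dimension three the vanishing cycles and the exceptional curves satisfy global relations. These produce the non-local factor $\Theta$, which has to be separated from the local contributions.

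The other tools also have a history. The two semistable degenerations with a common component, which we use to pass from $X_t$ to $Y$, appear in \cite{LR}, \cite{LLW}, and the deformation to the normal cone was applied to $\tau$ in \cite{Zh}. The study of degenerating Quillen metrics through the immersion formula is due to Bismut \cite{Bis} and Yoshikawa \cite{Yo}. The arithmetic Riemann-Roch theorem was applied to the BCOV torsion by Maillot-R\"ossler \cite{MR}.

The article is arranged as follows. In Section 2, we recall the two norms, compute $\beta$ for a pencil of quadrics and construct the two degenerations. In Section 3, we deduce Theorems \ref{t_restr}, \ref{t_trans} from a universality statement, and then prove this statement.

\medskip
\noindent\textbf{Notation.} We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\overline\partial$. Cohomology of spaces has coefficients in $\ZZ$. Isomorphisms of determinant lines are those of \cite{KM}; their signs play no role. We put $q(z):=z_1z_2-z_3z_4$ for $z\in\CC^4$.

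\section{Determinant lines and conifold degenerations}

In Sections 2.1 and 2.2, we recall the Quillen norm and the Hodge norm. In Section 2.3, we treat the model family. In Section 2.4, we construct the degenerations and choose metrics on them.

\subsection{Quillen norms and immersions of divisors}\label{s_quillen}

For a characteristic class $\phi$ and two Hermitian metrics $h,h'$ on a bundle, we denote by $\widetilde\phi(h,h')$ the Bott-Chern form of \cite{BGS}, with the sign convention $dd^c\widetilde\phi(h,h')=\phi(h')-\phi(h)$. Its construction is local, it depends smoothly on the data, and it vanishes where $h=h'$.

Let $X$ be a projective manifold, $g,g'$ K\"ahler metrics on it, and $h,h'$ Hermitian metrics on a bundle $\xi$. The anomaly formula of Bismut-Gillet-Soul\'e \cite{BGS} for the Quillen norms on $\lambda(\xi)$ reads
\begin{equation}\label{e_anomaly}
\log\frac{\nrm{\cdot}_Q^2(g,h)}{\nrm{\cdot}_Q^2(g',h')}
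=\int_X\widetilde\td(g,g')\,\ch(\xi,h)+\td(TX,g')\,\widetilde\ch(h,h').
\end{equation}
If $g$ is only Hermitian, we \emph{define} $\nrm{\cdot}_Q(g,h)$ by (\ref{e_anomaly}), with any K\"ahler metric $g'$, cf. \cite{BFL}. The result does not depend on $g'$, and (\ref{e_anomaly}) then holds for all Hermitian metrics. This allows us to glue metrics by partitions of unity.

Now let $M$ be a projective manifold, and let $D$ be a smooth divisor, cut out by a section $u$ of a line bundle $L$. For a bundle $\xi$ over $M$, restriction to $D$ gives an isomorphism
\begin{equation}
\iota:\lambda(\xi)\otimes\lambda(\xi\otimes L^{-1})^{-1}\to\lambda(\xi|_D).
\end{equation}
Choose Hermitian metrics on $TM$, $TD$, $L$, $\xi$. Let $\widetilde\td_D$ be the Bott-Chern form of the sequence $0\to TD\to TM|_D\xrightarrow{du}L|_D\to0$, with $dd^c\widetilde\td_D=\td(TM)-\td(TD)\td(L)$. Let $R$ be the additive genus of Gillet-Soul\'e \cite{GS}; it is given by an odd power series.

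\begin{thm}[Bismut-Lebeau {\cite[Theorem 0.1]{BL}}]\label{t_bl}
For the Quillen norms, $\log\nrm{\iota}^2$ is equal to
\begin{multline}\label{e_bl}
I(D,\xi):=-\int_M\td(TM)\,\ch(\xi)\,\td^{-1}(L)\log|u|^2\\
+\int_D\widetilde\td_D\,\ch(\xi)\,\td^{-1}(L)-\int_D\td(TD)\,\ch(\xi)\,R(L).
\end{multline}
\end{thm}

Here the Bott-Chern current of the Koszul complex of $u$ has been evaluated as in \cite{BGS2}, cf. \cite{Yo}. The theorem is stated in \cite{BL} for K\"ahler metrics. It holds for Hermitian ones, because by (\ref{e_anomaly}) and the Poincar\'e-Lelong formula both sides change by the same amount when the metric on $TM$ or on $TD$ is changed.

\subsection{Hodge norms and the BCOV invariant}\label{s_hodge}

Let $H$ be a finitely generated abelian group of rank $r$, with an effective pure Hodge structure of weight $w$ on $H_\CC$. If $x_1,\dots,x_r$ is a basis of $H$ modulo torsion, we put
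\begin{equation}
e(H):=\frac{(2\pi)^{wr/2}}{\#H_{\rm tors}}\;x_1\wedge\dots\wedge x_r\in\det H_\CC .
\end{equation}
This element is defined up to sign, and it is multiplicative in short exact sequences of groups of the same weight. Put $\lambda(H):=\otimes_{p\ge1}\det F^p=\otimes_p(\det\gr_F^p)^p$. Since $H_\CC=F^p\oplus\overline{F^{w+1-p}}$, we can define, for $\sigma_p\in\det F^p$,
\begin{equation}\label{e_hnorm}
\nrm{\sigma_1\otimes\dots\otimes\sigma_w}_H^2:=\prod_{p=1}^{w}\Big|\frac{\sigma_p\wedge\overline{\sigma_{w+1-p}}}{e(H)}\Big| .
\end{equation}
Suppose next that $H$ carries a mixed Hodge structure, and that a filtration $W$ of $H$ by \emph{subgroups} lifting the weight filtration is given. Then $\lambda(H)=\otimes_w\lambda(\gr^W_wH)$, and we endow it with the product norm. For a graded group, we put $\lambda(H^\bullet):=\otimes_j\lambda(H^j)^{(-1)^j}$. The following property is immediate from (\ref{e_hnorm}).
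\begin{equation}\label{e_mult}
\parbox{0.86\textwidth}{\emph{If a long exact sequence of mixed Hodge structures induces exact sequences of abelian groups on every $\gr^W_w$, then the induced isomorphism of the lines $\lambda$ is an isometry.}}
\end{equation}
For a smooth projective threefold, we have $\lambda(X)=\lambda(H^\bullet(X))$, and this defines the Hodge norm in (\ref{e_beta}). Similar descriptions of the normalization of $\tau$ are used in \cite{EFM}, \cite{Zh}.

The splitting principle gives the well-known identity (cf. \cite{BCOV}, \cite{FLY})
\begin{equation}\label{e_class}
\td(TX)\,\ch(\xi_X)=-c_2+\tfrac32c_3-\tfrac1{12}c_1c_3+\dots,
\end{equation}
where $c_j=c_j(TX)$ and the dots stand for terms of degree at least five.

\begin{lem}\label{l_metric}
For Hermitian metrics $g,g'$ on $TX$, we have
\begin{equation}
\beta(X,g,\eta)-\beta(X,g',\eta)=\frac1{12}\int_{{\rm div}\,\eta}\widetilde c_3(g,g').
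\end{equation}
In particular, $\beta$ depends only on the restriction of $g$ to the bundle $TX|_{{\rm div}\,\eta}$, and $\tau$ does not depend on $g$.
\end{lem}
\begin{proof}
By (\ref{e_anomaly}) and (\ref{e_class}), the logarithm of the ratio of the squared Quillen norms is
\[
-\frac1{12}\int_X\widetilde c_1(g,g')\,c_3(g)+c_1(g')\,\widetilde c_3(g,g').
\]
We have $\widetilde c_1(g,g')=\log|\eta|^2_{g'}-\log|\eta|^2_g$ and $c_1(g')=dd^c\log|\eta|_{g'}^2-\delta_{{\rm div}\,\eta}$. It remains to integrate by parts.
\end{proof}

\subsection{The pencil of quadrics}\label{s_model}

For $\theta\in\CC$, let $Q_\theta:=\{q(z)=\theta z_0^2\}\subset\PP^4$. It is smooth for $\theta\ne0$, and $Q_0$ is a cone with one node. Blowing up the plane $z_1=z_3=0$ gives a small resolution $P\to Q_0$, which is a $\PP^2$-bundle over $\PP^1$. All the $Q_\theta$ contain the surface $E_\infty:=\{z_0=q(z)=0\}\simeq\PP^1\times\PP^1$. In the chart $z_0=1$, consider the form
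\begin{equation}
\gamma_\theta:=\frac{dz_1\wedge dz_2\wedge dz_3\wedge dz_4}{dq}\Big|_{Q_\theta}.
\end{equation}
Its divisor, on $Q_\theta$ for $\theta\neq0$ and on $P$ for $\theta=0$, is $-3E_\infty$.

The subbundle $TQ_\theta|_{E_\infty}\subset T\PP^4|_{E_\infty}$ does not depend on $\theta$. It is the direct sum of $TE_\infty$ and of the line bundle $\nu$ spanned by $\partial/\partial z_0$, and this sum is orthogonal for the Fubini-Study metric. We call a metric on $Q_\theta$ or on $P$ \emph{standard at infinity} if it induces the Fubini-Study metric on $TE_\infty\oplus\nu$. By Lemma \ref{l_metric}, the numbers $\beta(Q_\theta):=\beta(Q_\theta,g,\gamma_\theta)$ and $\beta(P):=\beta(P,g,\gamma_0)$ are the same for all such metrics.

\begin{prop}\label{p_model}
For $\theta\ne0$, we have $\beta(Q_\theta)=\beta(P)+\frac13\log|\theta|$.
\end{prop}
\begin{proof}
The equations above define $Q_1$, $P$ and $E_\infty$ as smooth projective schemes over $\ZZ$, and the divisors of $\gamma_1$, $\gamma_0$ on these schemes are still $-3E_\infty$. Let $(X,\gamma)$ be $(Q_1,\gamma_1)$ or $(P,\gamma_0)$.

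\textbf{Step 1.} We show that a generator $\sigma$ of $\lambda(X)$ over $\ZZ$ has Hodge norm $1$. Over $\ZZ$, the cohomology of $\OO_X$ is $\ZZ$ in degree $0$. The cohomology of $\Omega^1_X$ is concentrated in degree $1$, where it is free on the classes of a basis of the Picard group. For $P$ this is the projective bundle formula. For $Q_1$ it follows from the conormal and restriction sequences, as $\OO_{Q_1}(-2)$ and $\Omega^1_{\PP^4}(-2)$ have no cohomology. By Serre duality and Poincar\'e duality, it follows that $H^j(X,\Omega^p)=0$ for $j\ne p$, and that $H^p(X,\Omega^p)$ is the lattice $(2\pi\sqrt{-1})^pH^{2p}(X(\CC))$. Hence $\nrm\sigma_H=1$.

\textbf{Step 2.} Let $g$ be a conjugation invariant Hermitian metric on $X$. The arithmetic Riemann-Roch theorem \cite[Theorem 7]{GS} states that
\[
-\log\nrm\sigma_Q=\widehat\deg\big(\widehat\td(TX)\,\widehat\ch(\xi_X)\big)-\frac12\int_{X(\CC)}\td(TX)\,\ch(\xi_X)\,R(TX).
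\]
It extends from K\"ahler to Hermitian metrics by (\ref{e_anomaly}). Let $r_1$ be the linear coefficient of $R$. For both threefolds, $\int c_1c_2=24\chi(\OO_X)=24$. So (\ref{e_class}), which also holds for arithmetic characteristic classes, gives
\[
\log\nrm\sigma_Q^2=\tfrac16\,\widehat\deg(\widehat c_1\widehat c_3)-24r_1 .
\]
We represent $\widehat c_1=-\widehat c_1(K_X)$ by the section $\gamma$, and obtain
\[
\widehat\deg(\widehat c_1\widehat c_3)=3\,{\rm ht}(g)+\frac12\int_{X(\CC)}c_3(g)\log|\gamma|_g^2,\qquad
{\rm ht}(g):=\widehat\deg\,\widehat c_3\big(TX|_{E_\infty},g\big).
\]
Together with Step 1, this yields
\begin{equation}\label{e_arr}
\beta(X,g,\gamma)=\tfrac12\,{\rm ht}(g)-24r_1 .
\end{equation}

\textbf{Step 3.} We identify $Q_1$ with $Q_\theta$ by $[z_0:z]\mapsto[\theta^{-1/2}z_0:z]$. Then $\gamma_\theta$ becomes $\theta\gamma_1$. A metric which is standard at infinity becomes a metric $g_\theta$ on $Q_1$, whose restriction to $TE_\infty\oplus\nu$ is the Fubini-Study metric, multiplied by $|\theta|^{-1}$ on $\nu$. By Lemma \ref{l_metric}, we may take $g_\theta$, and the metric $g_P$ on $P$, to be conjugation invariant. The bundle $TX|_{E_\infty}$ is $TE_\infty\oplus\nu$ over $\ZZ$ for both threefolds, so its class $\widehat c_3$ is $\widehat c_2(TE_\infty)\,\widehat c_1(\nu)$. Therefore
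\[
{\rm ht}(g_\theta)={\rm ht}(g_P)+\tfrac12\chi(E_\infty)\log|\theta|={\rm ht}(g_P)+2\log|\theta| .
\]
By (\ref{e_arr}), $\beta(Q_1,g_\theta,\gamma_1)=\beta(P)+\log|\theta|$. Replacing $\gamma_1$ by $\theta\gamma_1$ adds $-\frac1{12}\chi(Q_1)\log|\theta|^2=-\frac23\log|\theta|$, and the proposition follows.
\end{proof}

\subsection{Two degenerations with a common component}\label{s_degen}

We return to the setting of (\ref{e_assump}). Let $Z$ be the blow-up of $X_0$ at its nodes, let $E$ be the exceptional divisor, and let $U:=Z\setminus E$ be the smooth locus of $X_0$. The link of each node is $S^2\times S^3$. We filter $H^j(U)$ by setting $W_{j-1}=0$, $W_{j+1}=H^j(U)$, and
\begin{equation}\label{e_wu}
W_j=\begin{cases}\text{the kernel of the restriction to the links},&j=3,5,\\ H^j(U),&\text{otherwise.}\end{cases}
\end{equation}
We will see in Section \ref{s_limit} that this lifts the weight filtration.

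Near each $p_i$, we fix an analytic identification of $X_0$ with the cone $\{q=0\}\subset\CC^4$. If $Y$ is given, we arrange that it corresponds to $P$, by exchanging $z_3$ and $z_4$ if necessary. By versality, these coordinates extend to $\mathscr X$ in such a way that near $p_i$,
\begin{equation}\label{e_local}
\mathscr X=\{q(z)=c_it^{m_i}\},\qquad\eta=a_i\cdot\gamma_{c_it^{m_i}},
\end{equation}
where $c_i\in\CC^*$ and $a_i$ is a nowhere vanishing holomorphic function. We consider two families $f:M\to B$, each with a local coordinate $s$ on the base and with fibers $M_s$.

\smallskip
\noindent\textbf{(A)} Make the base change $t=s^2$, and blow up the singular point over $p_i$ successively $m_i$ times. Then $M_s=X_t$ for $s\ne0$. The exceptional divisor $V^i$ over $p_i$ is a chain. Its first $m_i-1$ components are $\PP^1$-bundles over $\PP^1\times\PP^1$, which meet their neighbours along two disjoint sections. Its last component is a smooth quadric. Removing the double locus from the last component leaves an affine quadric $A^i$, diffeomorphic to $T^*S^3$.

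\smallskip
\noindent\textbf{(B)} Blow up $Y\times\PP^1$ along the exceptional curves in $Y\times\{0\}$. Then $M_s=Y$ for $s\neq0$, and we take the form $\eta_0$ on every fiber. The exceptional divisor $V^i$ over $p_i$ is isomorphic to $P$. Removing the double locus from it leaves the total space $A^i$ of $\OO_{\PP^1}(-1)^{\oplus2}$. Here $a_i$ denotes the pull-back of $a_i|_{X_0}$.

\smallskip
In both cases, $M$ is smooth near the central fiber, which is the reduced normal crossing divisor
\[
M_0=Z+V,\qquad V:=V^1+\dots+V^k,\qquad Z\cap V=E .
\]
The Euler characteristic $\chi_A$ of $A^i$ is $0$ in case (A) and $2$ in case (B). After compactifying and resolving away from $M_0$, we may assume that $M$ is smooth and projective, and that all the fibers have normal crossing support. The sheaf $\Omega:=\Omega^1_{M/B}(\log)$ is then locally free on $M$, and $\Omega|_Z=\Omega^1_Z(\log E)$. We put $\xi:=\sum_p(-1)^pp\,\Lambda^p\Omega$.

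The same constructions apply to the cone $Q_0$, with the smoothing $Q_{c_it^{m_i}}$ in case (A), with the resolution $P$ in case (B), and with the forms $\gamma$. We call the result the \emph{$i$-th model} of $M$. All models share the component $Z_{\rm mod}$, the blow-up of $Q_0$ at its node. For small $\epsilon>0$, the compact neighborhood
\[
\NN^i:=\{|z|\le\epsilon,\ |s|\le\epsilon\}\subset M
\]
of $V^i$ is identified, together with the function $s$, with the corresponding subset of the $i$-th model. We put $\NN:=\cup_i\NN^i$.

We need the following Hermitian metrics: a metric $h$ on $\Omega^*$, a metric on $TM$, a metric on $TD$ for each component $D$ of $M_0$, and a metric on $\OO(D)$ for each component $D$ of $V$. We require that, outside a compact subset of the interior of $\NN$, the metric on $TZ$ is equal to $h$, and the canonical sections of these bundles $\OO(D)$ have norm $1$. We make the choices in the following order.
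\begin{enumerate}
\item Choose $h$ and the metric on the tangent bundle over $Z_{\rm mod}$, equal to the Fubini-Study metric near $E_\infty$.
\item Choose all the metrics on each model, extending those of item 1, with $h$ standard at infinity on the fibers near $s=0$.
\item Choose $h|_Z$ and the metric on $TZ$, equal to those of $Z_{\rm mod}$ near each $Z\cap\NN^i$.
\item Choose all the metrics on $M$, extending those of item 3, and equal on $\NN^i$ to those of the $i$-th model.
\end{enumerate}
All this is possible by partitions of unity. The choices in items 1 and 3 are made once, for $Y$ and for all the (finitely many) smoothings of $X_0$ under consideration.

By Deligne's theory \cite{De}, $\lambda(\xi|_Z)=\lambda(H^\bullet(U))$. So this line has a Quillen norm and, by (\ref{e_wu}), a Hodge norm. Writing $c_3(h):=c_3(\Omega^*,h)$, we put
\begin{equation}\label{e_betaz}
\beta_Z:=\log\frac{\nrm{\cdot}_Q^2}{\nrm{\cdot}_H^2}-\frac1{12}\int_{Z\setminus\NN}c_3(h)\log|\eta_0|_h^2-\frac1{12}\sum_{i=1}^k\int_{Z\cap\NN^i}c_3(h)\log|a_i|^2 .
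\end{equation}
This number involves only data on $Z$. \emph{It is therefore the same for all the degenerations (A) and (B).}

\section{The behavior of the BCOV invariant near nodal fibers}

In Section 3.1, we derive Theorems \ref{t_restr}, \ref{t_trans} from a universality statement. In Section 3.2, we study the limit of the Hodge norm. In Section 3.3, we study the limit of the Quillen norm and prove the universality statement.

\subsection{BCOV invariant on the nodal locus, proof of Theorems \ref{t_restr}, \ref{t_trans}}

We keep the notation of Section \ref{s_degen}. In case (A), $\Theta$ is given by (\ref{e_theta}) with $t=s^2$. In case (B), we put $\Theta:=1$. For small $s\neq0$, the metric $h$ is a Hermitian metric on $TM_s$, and we define
\begin{equation}
\rho(s):=\beta(M_s,h,\eta)-\beta_Z-\log\Theta+\frac{\chi_A}{12}\sum_{i=1}^k\log|a_i(p_i)|^2 .
\end{equation}
Let $\rho^i(s)$ be the same quantity for the $i$-th model.

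\begin{thm}[Universality]\label{t_univ}
In both cases (A) and (B), we have $\rho(s)=\sum_{i=1}^k\rho^i(s)+o(1)$ as $s\to0$.
\end{thm}

\begin{proof}[Proof of Theorems \ref{t_restr}, \ref{t_trans}]
We first evaluate the functions $\rho^i$, and then rewrite the result in terms of periods.

\textbf{Step 1.} Put $\kappa:=\beta(P)-\beta_{Z_{\rm mod}}$. For the models, the function $a_i$ is $1$. Also $\Theta=1$, since a smooth quadric threefold has $H^3=0$. Hence $\rho^i=\kappa$ in case (B). By Proposition \ref{p_model}, $\rho^i=\kappa+\frac13\log|c_it^{m_i}|$ in case (A). So Theorem \ref{t_univ} and Lemma \ref{l_metric} give
\begin{align}
\beta(X_t,\eta_t)&=\beta_Z+k\kappa+\log\Theta(t)+\frac13\sum_{i}\log|c_it^{m_i}|+o(1),\label{e_bx}\\
\beta(Y,\eta_0)&=\beta_Z+k\kappa-\frac13\sum_i\log|a_i(p_i)|.\label{e_by}
\end{align}
We have omitted the metrics, on which the left-hand sides do not depend. For the same reason, there is no error term in (\ref{e_by}).

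\textbf{Step 2.} The measure $|\gamma_\theta\wedge\overline\gamma_\theta|$ is a constant multiple of $|z|^{-2}$ times the Euclidean volume of $\{q=\theta\}$. The Euclidean volume of a quadric in a ball of radius $r$ is $O(r^6)$, so the mass of this measure in $\{|z|\le r\}$ is $O(r^4)$, uniformly in $\theta$. Consequently, $\nrm{\eta_t}\to\nrm{\eta_0}$, where $\nrm{\eta_0}^2:=|\int_U\eta_0\wedge\overline\eta_0|$.

For $\theta>0$, the vanishing sphere of $\{q=\theta\}$ bounds the ball $\{|z_1|^2+|z_3|^2\le\theta\}$ in the real subspace $z_2=\overline z_1$, $z_4=-\overline z_3$. The integral of $dz_1\wedge\dots\wedge dz_4$ over this ball is $\pm2\pi^2\theta^2$. Differentiating in $\theta$, and using homogeneity for complex $\theta$, we see that the period of $\gamma_\theta$ is $\pm(2\pi)^2\theta$. The form $\gamma_\theta$ has constant phase on the sphere, which shrinks to the node. Hence, by (\ref{e_local}),
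\begin{equation}\label{e_period}
\delta_i(t)\sim|a_i(p_i)\,c_it^{m_i}|\cdot\nrm{\eta_0}^{-1}.
\end{equation}

\textbf{Step 3.} We have $\chi(X_t)=\chi(U)$. By (\ref{e_tau}), (\ref{e_bx}) and (\ref{e_period}), the limit (\ref{e_limit}) exists and is equal to
\begin{equation}\label{e_value}
\exp(\beta_Z+k\kappa)\cdot\prod_i|a_i(p_i)|^{-1/3}\cdot\nrm{\eta_0}^{(\chi(U)+2k)/6}.
\end{equation}
Given two smoothings of $X_0$, we may rescale the forms so that they induce the same $\eta_0$. Then every term of (\ref{e_value}) is the same for both. This proves Theorem \ref{t_restr}. Finally, $\chi(Y)=\chi(U)+2k$, so by (\ref{e_by}) the number (\ref{e_value}) is $\tau(Y)$. This proves Theorem \ref{t_trans}.
\end{proof}

\subsection{Hodge norm near the singular fiber}\label{s_limit}

Everything in this section and in the next one applies to the models as well.

The lines $\lambda(\xi|_{M_s})$ form a holomorphic line bundle near $s=0$. Let $\sigma(s)$ be a holomorphic frame of it. Write $\Omega^p:=\Lambda^p\Omega$. The exact sequence of complexes
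\begin{equation}\label{e_ses}
0\to\Omega^\bullet(-Z)|_V\to\Omega^\bullet|_{M_0}\to\Omega_Z^\bullet(\log E)\to0
\end{equation}
allows us to write
\begin{equation}\label{e_split}
\sigma(0)=\sigma_Z\otimes\sigma^1\otimes\dots\otimes\sigma^k,\qquad\sigma_Z\in\lambda(\xi|_Z),\quad\sigma^i\in\lambda(\xi(-Z)|_{V^i}).
\end{equation}

Let us identify the last lines. Filter $\Omega^p(-Z)|_{V^i}$ by the order of vanishing on the successive components of the chain. On a component which is a $\PP^1$-bundle, the graded piece restricts to a sum of copies of $\OO(-1)$ on every fiber, so it has no cohomology. On the last component, the graded piece is the sheaf of logarithmic $p$-forms which vanish along the boundary of $A^i$. These sheaves compute $H_c^\bullet(A^i)$ with its Hodge filtration. Hence $\lambda(\xi(-Z)|_{V^i})=\lambda(H^\bullet_c(A^i))$. The nonzero groups $H_c^j(A^i)$ are
\begin{equation}\label{e_hc}
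\text{(A)}\quad H_c^3=\ZZ(-1),\ \ H_c^6=\ZZ(-3);\qquad\qquad\text{(B)}\quad H_c^4=\ZZ(-2),\ \ H_c^6=\ZZ(-3).
\end{equation}
They are pure, so $\nrm{\sigma^i}_H$ is defined.

\begin{prop}\label{p_hodge}
As $s\to0$, we have
$\ \nrm{\sigma(s)}_H^2\sim\Theta^{-1}\cdot\nrm{\sigma_Z}_H^2\cdot\prod_i\nrm{\sigma^i}_H^2$.
\end{prop}
\begin{proof}
We use the following results of Steenbrink \cite{St}, see also \cite[Chapter 11]{PS}. The complex $\Omega^\bullet|_{M_0}$ represents the nearby cycles. Its hypercohomology, with the filtration by degree, is the limit mixed Hodge structure $H^\bullet_{\lim}$, whose lattice is $H^\bullet(M_s)$. The sheaves $R^jf_*\Omega^p$ are locally free near $0$, and they are the Hodge graded pieces of the canonical extension of the Gauss-Manin bundle. In particular, $\sigma(0)\in\lambda(H^\bullet_{\lim})$.

In case (A), we filter $H^3(X_t)$ by
\[
W_2:=\Lambda\ \subset\ W_3:=\{x:\langle x,v_i\rangle=0\text{ for all }i\}\ \subset\ W_4:=H^3(X_t).
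\]
Rationally, $W_2={\rm Im}\,N$ and $W_3=\ker N$, so this lifts the monodromy weight filtration. In the other degrees, and in case (B), the monodromy is trivial and $H^j_{\lim}$ is pure. Thus, $\nrm{\sigma(0)}_H$ is defined.

\textbf{Step 1.} We prove that $\nrm{\sigma(0)}_H=\nrm{\sigma_Z}_H\prod_i\nrm{\sigma^i}_H$.

The sequence (\ref{e_ses}) is the filtered de Rham realization of the triangle which separates the nearby cycles into their parts over $M_0\setminus Z$ and over $Z$. The part over $Z$ is the derived direct image of the constant sheaf on $U$. So the hypercohomology sequence of (\ref{e_ses}) is the complexification of the sequence of the pair $(M_s,M_s\setminus\NN)$,
\begin{equation}\label{e_les}
\dots\to\oplus_iH_c^j(A^i)\to H^j_{\lim}\to H^j(U)\to\oplus_iH_c^{j+1}(A^i)\to\dots,
\end{equation}
and (\ref{e_les}) is a sequence of mixed Hodge structures, cf. \cite{PS}, \cite{Sa}. The Hodge spectral sequences of the three complexes degenerate at $E_1$. Hence the cohomology sequence of the degree $p$ part of (\ref{e_ses}) is $\gr^p_F$ of (\ref{e_les}), and the isomorphism used in (\ref{e_split}) is the one induced by (\ref{e_les}).

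By (\ref{e_mult}), it remains to check exactness on $\gr^W$ over $\ZZ$. By (\ref{e_hc}), the sequence (\ref{e_les}) breaks up as follows. In both cases, we get isomorphisms in degrees $0$ and $1$, and the sequence
\begin{equation}\label{e_top}
0\to H^5_{\lim}\to H^5(U)\to\ZZ(-3)^k\to H^6_{\lim}\to0 .
\end{equation}
In case (A), the rest is
\begin{equation}\label{e_seqa}
0\to H^2_{\lim}\to H^2(U)\to\ZZ(-1)^k\to\Lambda\to0,\qquad H^3_{\lim}/\Lambda\simeq H^3(U),\qquad H^4_{\lim}\simeq H^4(U).
\end{equation}
In case (B), it is
\begin{equation}\label{e_seqb}
H^2(Y)\simeq H^2(U),\qquad0\to H^3(Y)\to H^3(U)\to\ZZ(-2)^k\to H^4(Y)\to H^4(U)\to0 .
\end{equation}
The maps $H^5(U)\to\ZZ(-3)^k$ and $H^3(U)\to\ZZ(-2)^k$ are the restrictions to the links, followed by isomorphisms. In case (A), the restriction of $x\in H^3(X_t)$ to the $i$-th link is $\pm\langle x,v_i\rangle$, because the sphere $S_i$ is homologous to a generator of the third homology of the link. So in (\ref{e_top}), (\ref{e_seqa}) and (\ref{e_seqb}), the subgroup $W_jH^j(U)$ of (\ref{e_wu}), for $j=3,5$, is exactly the image of $W_jH^j_{\lim}$. This shows that (\ref{e_wu}) lifts the weight filtration, and that each $\gr^W_w$ of (\ref{e_les}) is exact over $\ZZ$.

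\textbf{Step 2.} We prove that $\nrm{\sigma(s)}_H^2\sim\Theta^{-1}\nrm{\sigma(0)}_H^2$.

If the monodromy on $H^j$ is trivial, the Hodge filtration extends holomorphically to $s=0$, with a pure limit. The norm (\ref{e_hnorm}) on $\lambda(H^j)$ is then continuous. It remains to treat $H^3$ in case (A). As $\lambda(H^3)$ enters with the exponent $-1$, we must show that the squared norm of a frame of $\lambda(H^3)$ is asymptotic to $\Theta$ times its squared norm at $s=0$.

The logarithm of the monodromy in $s$ is $N'=\pm2N$. Put $\zeta:=\log s/(2\pi\sqrt{-1})$ and $y:=\zeta-\overline\zeta$. In a flat trivialization, frames of the extended bundles $\det F^p$ have the form $\exp(\zeta N')\sigma_p(s)$, where $\sigma_p(s)$ is holomorphic at $0$ and $\sigma_p(0)$ spans $\det F^p_{\lim}$. Since $\det\exp(\overline\zeta N')=1$, the $p$-th factor of (\ref{e_hnorm}) is
\begin{equation}\label{e_factor}
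\Big|\frac{\exp(yN')\sigma_p(s)\wedge\overline{\sigma_{4-p}(s)}}{e_2\,e_3\,e_4}\Big|,\qquad e_w:=e(\gr^W_wH^3).
\end{equation}
Here we used that $e(H^3(X_t))=e_2e_3e_4$; the powers of $2\pi$ agree because $\gr_2^W$ and $\gr^W_4$ both have rank $\mu$. The numerator is a polynomial in $y$. Replacing $\sigma_p(s)$ and $\sigma_{4-p}(s)$ by their values at $0$ changes it by $O(|s||y|^\mu)=o(1)$. By (\ref{e_seqa}), $\gr_2^W$ has type $(1,1)$, and hence $\gr_4^W$ has type $(2,2)$.

Let $p=3$. Then $F^3_{\lim}\subset W_3$ is killed by $N'$, so $y$ disappears from (\ref{e_factor}). On each $\gr^W_w$, the subspaces $F^3$ and $\overline{F^1}$ are complementary. So the limit of (\ref{e_factor}) is the product of the three determinants on the graded pieces. The factor for $p=1$ is equal to the factor for $p=3$, by conjugation.

Let $p=2$. Write $\sigma_2(0)=\alpha\wedge x_1\wedge\dots\wedge x_\mu$, where $\alpha$ spans $\det(F^2_{\lim}\cap W_3)$ and the $x_l$ project to a basis of $\gr_4^W$. Let $x\in\det\gr^W_4$ be their exterior product. The term of highest degree in $y$ of the numerator is
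\[
\pm\,y^\mu\,N'x_1\wedge\dots\wedge N'x_\mu\wedge\alpha\wedge\overline\alpha\wedge\overline x_1\wedge\dots\wedge\overline x_\mu .
\]
The exact sequence $0\to\gr^W_4\xrightarrow{N}\Lambda\to\Lambda/{\rm Im}\,N\to0$ shows that $\Lambda^\mu N$ maps $e_4$ to $\pm(2\pi)^\mu[\Lambda:{\rm Im}\,N]\,e_2$. Also $2\cdot2\pi|y|=\log|t|^{-2}$. So (\ref{e_factor}) is asymptotic to
\[
\Theta\cdot|\alpha\wedge\overline\alpha/e_3|\cdot|x/e_4|^2 .
\]
Apart from $\Theta$, the three factors we have found multiply to the product of the squared norms (\ref{e_hnorm}) on $\lambda(\gr^W_2)$, $\lambda(\gr_3^W)$ and $\lambda(\gr^W_4)$. This finishes the proof.
\end{proof}

\begin{rem}\label{r_quintic}
In the example (\ref{e_quintic}), all the $m_i$ are $1$. The $16$ exceptional curves are homologous and have degree one over $\PP^1$, and the cohomology of $Y$ has no torsion by the Lefschetz theorem. By (\ref{e_seqa}) and (\ref{e_seqb}), for suitable orientations, $\Lambda=\ZZ^{16}/\ZZ(1,\dots,1)$, and the vectors $(\langle x,v_i\rangle)_i$ fill the sublattice where the coordinates add up to zero. Hence $\mu=15$ and $[\Lambda:{\rm Im}\,N]=16$.
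\end{rem}

\subsection{Universality of the contribution of a node, proof of Theorem \ref{t_univ}}

Call a function of $s$ \emph{local} if it has the form $\sum_i\varphi^i(s)$, where $\varphi^i$ is computed from the function $s$, the metrics and the form $\gamma$ on $\NN^i$ alone. We will show that $\rho(s)$ is a local function $\sum_i\varphi^i(s)$, up to $o(1)$. The same computation on the $i$-th model gives $\rho^i=\varphi^i+o(1)$ with the same $\varphi^i$, since the data on $\NN^i$ are the same. Theorem \ref{t_univ} follows from this.

\medskip
\textbf{Step 1.} We apply the immersion formula to $M_s$ and to the components of $M_0$.

Let $L_s:=f^*\OO_B(s)$, and let $u_s$ be its section which cuts out $M_s$. These bundles form a holomorphic family, obtained from the diagonal of $B\times B$. We choose metrics on them, pulled back from $B$ and smooth in $s$, such that $|u_s|=|f-s|$ over a disc containing $f(\NN)$.

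Enumerate the components of $M_0$ as $D_0=Z,D_1,\dots,D_l$, where each chain $V^i$ is listed in its natural order. Let $u_{D_j}$ be the canonical section of $\OO(D_j)$. The bundles $\OO(D_j)$, $j\geq1$, have been given metrics. We endow $\OO(Z)$ with the metric for which $L_0=\otimes_j\OO(D_j)$ is an isometry, and we put
\[
\xi_j:=\xi(-D_0-\dots-D_{j-1}).
\]
The line $\lambda(\xi(-Z)|_{V^i})$ is the tensor product of the lines $\lambda(\xi_j|_{D_j})$ for $D_j\subset V^i$. It inherits a Quillen norm, which is computed on $\NN^i$.

The isomorphisms
\[
\iota_s:\lambda(\xi)\otimes\lambda(\xi\otimes L_s^{-1})^{-1}\to\lambda(\xi|_{M_s})
\]
are defined and holomorphic for all small $s$, including $s=0$. The source is formed on the fixed smooth manifold $M$, so its Quillen norm is smooth in $s$ by \cite{BGS}. At $s=0$, the source is isometric to the telescoping product
\[
\bigotimes_{j=0}^l\lambda(\xi_j)\otimes\lambda(\xi_j(-D_j))^{-1}.
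\]
By the associativity of the determinant functor, $\iota_0$ is the tensor product of the isomorphisms $\iota$ for the pairs $(D_j,\xi_j)$, followed by the isomorphism used in (\ref{e_split}). Hence Theorem \ref{t_bl}, with the metric $h$ on $TM_s$, gives
\begin{equation}\label{e_qdiff}
\log\nrm{\sigma(s)}_Q^2-\log\nrm{\sigma_Z}_Q^2-\sum_{i}\log\nrm{\sigma^i}_Q^2=I(M_s,\xi)-\sum_{j=0}^lI(D_j,\xi_j)+o(1).
\end{equation}

\textbf{Step 2.} We show that the right-hand side of (\ref{e_qdiff}) is local up to $o(1)$, by examining in turn the three integrals in (\ref{e_bl}).

As $s\to0$, we have $\log|u_s|^2\to\log|u_0|^2$ in $L^1(M)$. So the first integrals contribute, up to $o(1)$,
\[
-\int_M\td(TM)\Big(\ch(\xi)\,\td^{-1}(L_0)\log|u_0|^2-\sum_{j=0}^l\ch(\xi_j)\,\td^{-1}(\OO(D_j))\log|u_{D_j}|^2\Big).
\]
Outside $\NN$, we have $|u_{D_j}|=1$ for $j\ge1$, and $(\OO(Z),u_Z)$ is isometric to $(L_0,u_0)$. The integrand therefore vanishes outside $\NN$, and this contribution is local.

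The second integrals over $D_j$, $j\ge1$, over $Z\cap\NN$ and over $M_s\cap\NN$ are local by definition. Outside $\NN$, the map $f$ is a submersion near $Z$, and the metric on $TZ$ is $h$. So the Hermitian exact sequence $0\to TM_s\to TM\to L_s\to0$ converges smoothly there to the corresponding sequence for $Z$. Hence the second integral over $M_s\setminus\NN$ converges to the one over $Z\setminus\NN$, and the two cancel up to $o(1)$.

The third integral over $M_s$ vanishes, since $L_s$ is flat near $M_s$ and $R$ has no constant term. For the same reason, the form $R(\OO(Z))$ vanishes on $Z\setminus\NN$. So the third integral over $Z$ is local, and so are those over $D_j$, $j\ge1$.

The ratios $\nrm{\sigma^i}_Q/\nrm{\sigma^i}_H$ are also computed on $\NN^i$. Combining (\ref{e_qdiff}) with Proposition \ref{p_hodge}, we obtain
\begin{equation}\label{e_ratio}
\log\frac{\nrm{\sigma(s)}_Q^2}{\nrm{\sigma(s)}_H^2}=\log\frac{\nrm{\sigma_Z}_Q^2}{\nrm{\sigma_Z}_H^2}+\log\Theta+(\text{local})+o(1).
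\end{equation}

\textbf{Step 3.} It remains to treat the integral in (\ref{e_beta}). The Chern form of $(TM_s,h)$ is the restriction of the smooth form $c_3(h)$ on $M$. Outside $\NN$, the integral of $c_3(h)\log|\eta|_h^2$ over $M_s$ converges to the one over $Z$. This remains true for the models, where $\eta$ has a pole along the surface $E_\infty$, which is the same in every fiber.

On $\NN^i$, we have $\log|\eta|_h^2=\log|\gamma|_h^2+\log|a_i|^2$. The integral of $c_3(h)\log|\gamma|^2_h$ over $M_s\cap\NN$ is local. The function $\log|a_i|^2$ is smooth on $\NN^i$ and constant on $V^i$, and the currents of integration over $M_s$ converge to the one over $M_0$. Hence
\[
\int_{M_s\cap\NN^i}c_3(h)\log|a_i|^2\ \longrightarrow\ \int_{Z\cap\NN^i}c_3(h)\log|a_i|^2+\log|a_i(p_i)|^2\int_{V^i}c_3(h).
\]
On each component of $V^i$, the bundle $\Omega^*$ is the logarithmic tangent bundle. So the integral of $c_3(h)$ over this component is the Euler characteristic of the complement of its double locus. This is $0$ for the $\PP^1$-bundles, and $\chi_A$ for the last component. Thus, $\int_{V^i}c_3(h)=\chi_A$.

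Together with (\ref{e_beta}), (\ref{e_betaz}) and (\ref{e_ratio}), this gives
\[
\beta(M_s,h,\eta)=\beta_Z+\log\Theta-\frac{\chi_A}{12}\sum_i\log|a_i(p_i)|^2+(\text{local})+o(1).
\]
So $\rho(s)$ is local up to $o(1)$, and Theorem \ref{t_univ} is proved. \qed

\end{document}
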